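\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\id}{{\rm id}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\kf}{\mathcal{F}}
\newcommand{\ki}{\mathcal{I}}
\newcommand{\km}{\mathcal{M}}
\newcommand{\kr}{\mathcal{R}}
\newcommand{\ku}{\mathcal{U}}
\newcommand{\kw}{\mathcal{W}}
\newcommand{\ky}{\mathcal{Y}}
\newcommand{\kz}{\mathcal{Z}}

\begin{document}

\title[Bloch's conjecture for anti-symplectic involutions]{Bloch's conjecture for anti-symplectic involutions of manifolds of ${\rm K3}^{[n]}$-type}
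\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bloch's conjecture for every anti-symplectic involution of a projective hyperk\"ahler manifold of ${\rm K3}^{[n]}$-type. In particular, all fixed points are rationally equivalent. This includes the $20$-dimensional families of degree two, whose very general members have no associated K3 surface.
\end{abstract}
\maketitle

By work of Voisin \cite{Voi} and Huybrechts \cite{Huy}, a symplectic automorphism of finite order of a complex projective K3 surface is the identity on zero-cycles. By \cite{BKL}, an anti-symplectic involution is $-1$ on zero-cycles of degree zero. Now let $Y$ be a projective hyperk\"ahler manifold of dimension $2n$ with symplectic form $\sigma$. The conjectures of Bloch and Beilinson predict that $\CH_0(Y)$ consists of $n+1$ pieces, the $k$-th of which is governed by $\sigma^k$ and is detected by $k$-fold products of cycles of codimension two. An involution $\iota$ with $\iota^*\sigma=-\sigma$ should therefore act on the $k$-th piece by $(-1)^k$. We prove this for all deformations of Hilbert schemes of K3 surfaces.

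Chow groups have rational coefficients. For $\CH_0(Y)$ nothing is lost, as the integral group is torsion free. If $L\in\CH^2(Y\times W)$, we write $L_y\in\CH^2(W)$ for its restriction to $\{y\}\times W$. The rule $y\mapsto L_y^{\times k}$ is given by a correspondence and so defines a homomorphism
$$L^{\times k}:\CH_0(Y)\longrightarrow\CH^{2k}(W^k),$$
which for $k=0$ is the degree.

\begin{theorem}\label{thm:main}
Let $\iota$ be an anti-symplectic involution of a projective hyperk\"ahler manifold $Y$ of ${\rm K3}^{[n]}$-type, $n\geq2$. Then there exist a smooth projective variety $W$, possibly disconnected, and a class $L\in\CH^2(Y\times W)$ such that

{\rm i)} $L_{\iota(y)}=-L_y$ for all $y\in Y$, and

{\rm ii)} the maps $L^{\times0},\ldots,L^{\times n}$ are jointly injective on $\CH_0(Y)$.
\end{theorem}

So the subgroups $F^k=\bigcap_{j<k}\ker(L^{\times j})$ form a filtration
$$\CH_0(Y)=F^0\supset F^1\supset\ldots\supset F^{n+1}=0,$$
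and $\iota$ acts on $F^k/F^{k+1}$ by $(-1)^k$. Since $2L_y=L_y-L_{\iota(y)}$, one also obtains a statement in which no auxiliary object appears.

\begin{corollary}\label{cor:fix}
If $[y]-[\iota(y)]=[y']-[\iota(y')]$ in $\CH_0(Y)$, then $[y]=[y']$. In particular, any two fixed points of $\iota$ are rationally equivalent in $Y$.
\end{corollary}

For example, a polarization of Beauville--Bogomolov square two always defines an anti-symplectic involution, and its fixed locus is a non-empty Lagrangian submanifold \cite{FMOS}. Thus, for every $n$, all members of these locally complete families contain a constant cycle Lagrangian, as conjectured by Voisin \cite{VoiCoiso}.

For K3 surfaces, the results of \cite{Huy,Voi} have been extended to all symplectic and anti-symplectic automorphisms by Li, Yu, and Zhang \cite{LYZ} and by Chen and Li \cite{CL}. Symplectic automorphisms of manifolds of generalized Kummer type are treated in \cite{CLZ}. For ${\rm K3}^{[n]}$-type the closest work is again \cite{LYZ}. There, Bloch's conjecture is proved, among other cases, for moduli spaces of stable objects on K3 surfaces of Picard number at least three. The fixed locus of an anti-symplectic involution is shown to be a constant cycle subvariety if the invariant lattice has rank at least two or if $n\leq2$; for double EPW sextics see \cite{Zha}. The case of an invariant lattice of rank one and $n\geq3$ is left open in \cite{LYZ}. There the very general $Y$ is not a moduli space of objects on any K3 surface, twisted or not.

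Our main point concerns the families of degree two. We replace the missing K3 surface by a fourfold $Z$ of ${\rm K3}^{[2]}$-type. We realize $Y$ as a moduli space of twisted complexes $F_y$ on $Z$ in such a way that $\iota$ becomes the duality $F\mapsto F^\vee[-1]$. Then $L_y=\ch_2(F_y)$ is visibly anti-invariant, and Markman's formula for the diagonal recovers $[y]$ from the whole of $\ch(F_y)$. The difficulty is the invariant component $\ch_3(F_y)$. It is eliminated by an identity involving the cotangent bundle of the Hilbert square (Proposition \ref{prop:omega}), which persists under deformation.

The use of Markman's formula \cite{MaGen} for zero-cycles is due to Marian and Zhao \cite{MZ}. The idea of deforming $Y$ together with a dual fourfold goes back to O'Grady \cite{OG}, and that of following the derived category of a K3 surface along deformations of its Hilbert scheme to Markman and Mehrotra \cite{MM}. We prove nothing new about symplectic automorphisms, nor about Bloch's conjecture for arbitrary correspondences.

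\section{Proof}

A twisted perfect complex is a perfect complex of pure weight on a $\mu_m$-gerbe. The gerbe has the same rational Chow ring as its base, and $\ch$ denotes the Chern character on the gerbe. It is compatible with tensor products and duals, and Grothendieck--Riemann--Roch holds for a projection along which the twist is trivial. For $\kappa\in\CH^*(Y)$ we write $c_{2n}(\kappa)$ for the $2n$-th Chern class, computed as if $\kappa$ were a Chern character.

\subsection{}
Say that $(Y,\iota)$ has property $(*)$ if there are a smooth projective $W$, a class $L\in\CH^2(Y\times W)$ with $(\iota\times\id)^*L=-L$, and classes $\Gamma_k\in\CH^*(W^k\times Y)$ such that
\begin{equation}\tag{$*$}
[y]=\sum_{k=0}^n\Gamma_{k*}(L_y^{\times k})\qquad\text{for all }y\in Y.
\end{equation}
This clearly implies Theorem \ref{thm:main}. Both sides of $(*)$ are given by correspondences, so it is enough to check the equality on a dense open subset. In particular, $(*)$ is invariant under equivariant birational maps.

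\begin{lemma}\label{lem:crit}
Let $K\in\CH^*(Y\times Y)$, $L'\in\CH^2(Y\times W)$ and $\Gamma\in\CH^*(W\times Y)$. Assume that for $y,y'$ in a dense open subset

{\rm a)} $c_{2n}(K_y)=[y]$,

{\rm b)} $K_y-K_{y'}=\Gamma_*(L'_y-L'_{y'})$,

{\rm c)} $L'_y+L'_{\iota(y)}$ is independent of $y$.

\noindent Then $(*)$ holds.
\end{lemma}

\begin{proof}
Put $L=\frac12(L'-(\iota\times\id)^*L')$. By b) and c), $K_y=\kappa+\Gamma_*L_y$ with $\kappa$ constant. The class $L_y$ is homologically trivial, so $\Gamma_*L_y$ has no components of codimension $0$ or $1$. Hence $c_{2n}(K_y)$ is a polynomial of degree at most $n$ in the components of $\Gamma_*L_y$, with coefficients in $\CH^*(Y)$. A product of $k$ such components is the image of $L_y^{\times k}$ under a correspondence.
\end{proof}

\begin{lemma}\label{lem:spec}
Let $\ky\to T$ be a smooth projective family with a fibrewise involution over an irreducible variety. If $(*)$ holds for all $t$ in a set not contained in a countable union of proper subvarieties, then it holds for all $t\in T$.
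\end{lemma}

\begin{proof}
The family is defined over a countable algebraically closed field, and some $t$ in the given set is generic over it. So $(*)$ holds for the geometric generic fibre, and hence for every very general fibre. Restricting to a curve and making a finite base change, we may assume that $T$ is a smooth curve and that $W$, $L$, $\Gamma_k$ are defined over its generic point. Let $0\in T$.

Choose a regular projective model $\kw$ of $W$ whose fibre over $0$ has smooth components $W_i$, and extend $L$ to an anti-invariant class on $\ky\times_T\kw$. Choose a regular projective model $\kw_k$ of $W^k$ which dominates the fibre power of $\kw$ and has fibre $\sum m_jV_j$ over $0$, with $V_j$ smooth. Extend $\Gamma_k$ to $\kw_k\times_T\ky$. The correspondence $y\mapsto\Gamma_{k*}(L_y^{\times k})$ specializes to the sum, with multiplicities $m_j$, of the analogous correspondences through the $V_j$. Each $V_j$ maps to a product $W_{i_1}\times\ldots\times W_{i_k}$. By the projection formula, the specialization has the form required in $(*)$, with $\bigsqcup W_i$ in place of $W$. Finally, after a base change every point of $\ky_0$ lies on a section, so the equality $(*)$ specializes.
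\end{proof}

\subsection{}\label{sec:lattice}
We recall some facts from \cite[Sec.\ 9]{MaSurvey}. The lattice $H^2(Y,\ZZ)$ comes with an embedding, as $v^\perp$ with $v^2=2n-2$, into the even unimodular lattice $\Lambda$ of signature $(4,20)$. One extends the Hodge structure by declaring $v$ to be algebraic. The pair $(\Lambda,\pm v)$ determines $Y$ up to birational equivalence, and for a moduli space of stable objects it is the Mukai lattice with the Mukai vector. Birational automorphisms act faithfully on $H^2(Y,\ZZ)$, and their action extends to $\Lambda$.

So $\iota^*$ extends to an involution $g$ of $\Lambda$ with $g(v)=\varepsilon v$, $\varepsilon=\pm1$. The pair $(Y,\iota)$ belongs to an irreducible projective family of pairs whose periods fill an open subset of the period domain of the anti-invariant part of $H^2(Y,\ZZ)$. By Lemma \ref{lem:spec} we may assume that $(Y,\iota)$ is very general in this family. In particular, $\NS(Y)=H^2(Y,\ZZ)^\iota$.

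The invariant lattice $\Lambda^g$ is even and $2$-elementary. It has signature $(2,r)$ if $\varepsilon=1$ and $(1,r)$ if $\varepsilon=-1$. One of the following holds:

i) $\Lambda^g$ contains a primitive isotropic vector $e$.

ii) $\varepsilon=1$ and $\Lambda^g\cong\langle2\rangle\oplus\langle2\rangle$.

iii) $\varepsilon=-1$ and $\Lambda^g=\NS(Y)\cong\langle2\rangle$.

Indeed, for $r=0$ only the lattices in ii) and iii) exist. Let $r>0$. In rank two the determinant is $-1$ or $-4$, so the lattice is isotropic. In higher rank it is isotropic over $\RR$ and over $\QQ_p$ for all odd $p$. In rank three it is then isotropic over $\QQ_2$ by Hilbert reciprocity, and in rank at least five this is automatic. If it had rank four and were anisotropic over $\QQ_2$, its determinant $\pm2^a$ would be a square in $\QQ_2$, hence in $\QQ$. The form would then be similar to the norm form of a quaternion algebra ramified only at $2$, which is impossible.

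\subsection{}\label{sec:iso}
In case i) we follow the method of \cite{LYZ}. There is a projective twisted K3 surface $(X,\alpha)$ with $\widetilde H(X,\alpha,\ZZ)\cong\Lambda$ and $e=(0,0,1)$, see \cite[Sec.\ 2]{HuyCubic}. The involution $g$ induces a Hodge involution $\bar g$ of $H^2(X,\ZZ)=e^\perp/\ZZ e$, which is $-1$ on $H^{2,0}$. From the signature of $\Lambda^g$ one sees that $\varepsilon\bar g$ fixes a class of positive square in $\NS(X)$. By the Torelli theorem, $\varepsilon\bar g=w\circ\tau^*$, with $w$ in the Weyl group and $\tau$ an automorphism with $\tau^2=\id$. Since $\tau^*=-\varepsilon$ on $H^{2,0}(X)$, we have $\tau^*=-\varepsilon$ on $\CH_0(X)_{\rm hom}$. This is \cite{BKL} for $\varepsilon=1$ and \cite{Voi} for $\varepsilon=-1$.

Compose $\tau^*$ with spherical twists in twisted line bundles on $(-2)$-curves that realize $w$ and, if $\varepsilon=-1$, with $E\mapsto E^\vee[1]$. The composite acts like $\varepsilon g$ on $e$ and on $e^\perp/\ZZ e$. So its action differs from $\varepsilon g$ by the exponential of an integral class in $H^2(X,\ZZ)$, which is realized by a change of B-field and a line bundle twist, see \cite{HS}. We obtain an autoequivalence or anti-autoequivalence $\Psi$ of $\Db(X,\alpha)$ with the following properties: it acts on $\Lambda$ by $\varepsilon g$, hence fixes $v$, and it acts by $-1$ on the group $\CH_0(X)_{\rm hom}$ of numerically trivial classes in $K_0(X,\alpha)_\QQ$.

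All functors used preserve the distinguished component of the space of stability conditions. This component covers its period domain, and the deck transformations are induced by cohomologically trivial autoequivalences, see \cite{Bri}, \cite[Sec.\ 3]{HMS} and \cite[Sec.\ 2]{BM}. Such autoequivalences act trivially on $\CH_0(X)_{\rm hom}$ by \cite[Thm.\ 3.6]{LYZ}.

Choose a $v$-generic stability condition in this component whose central charge spans a $g$-invariant positive plane. For $\varepsilon=1$ every algebraic plane is invariant. For $\varepsilon=-1$ take the plane spanned by $v$ and a very general positive $x\in\Lambda^g_\RR$; the only algebraic classes orthogonal to $x$ are the multiples of $v$. After composing with a deck transformation, $\Psi$ fixes this stability condition up to the action of $\widetilde{\rm GL}{}^+_2(\RR)$. It then induces an automorphism $\varphi$ of the moduli space $M$ of stable objects of class $v$. On $H^2(M,\ZZ)=v^\perp$ it acts by $\pm g$, and the sign is $+$ because $\varphi$ preserves the ample cone. Thus $(M,\varphi)$ is birational to $(Y,\iota)$.

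Let $\ku$ be the twisted universal family, with fibres $E_y$, and put
$$K=-\ch\,\RHom_X(\ku,\ku),\qquad L'=\ch_2(\ku).$$
Condition a) of Lemma \ref{lem:crit} is Markman's formula $c_{2n}(K)=[\Delta_M]$, see \cite{MaGen}, and \cite{MZ,Bul} for stable objects on twisted K3 surfaces and in K3 categories. Condition b) is Riemann--Roch, since $\ch(E_y)-\ch(E_{y'})=L'_y-L'_{y'}$. Condition c) holds because $\Psi$ acts by $-1$ on $[E_y]-[E_{y'}]$. This settles case i).

\subsection{}
In case ii) the K3 surface is replaced by a Gushel--Mukai fourfold $X$. The Mukai lattice of its Kuznetsov component ${\rm Ku}(X)$ contains a distinguished algebraic sublattice $\langle2\rangle\oplus\langle2\rangle$, see \cite{KP}, and the period map is dominant \cite{DIM}. The primitive embedding of this lattice into $\Lambda$ is unique up to isometry. So $\Lambda$ is the Mukai lattice of ${\rm Ku}(X)$ for a very general $X$. By \cite{PPZ}, ${\rm Ku}(X)$ has a stability condition, and the moduli space $M$ of stable objects of class $v$ is of ${\rm K3}^{[n]}$-type with lattice $(\Lambda,v)$.

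Let $\Psi$ be the composition of $-\otimes\ko_X(1)$, the left mutation through the exceptional bundles $\ko_X$ and $U_X^\vee$, and the shift $[-1]$. This is an involution of ${\rm Ku}(X)$, which acts on $\Lambda$ by $g$, see \cite{KP} and \cite[Sec.\ 5]{BP}. For very general $X$ the stability conditions on ${\rm Ku}(X)$ form a single $\widetilde{\rm GL}{}^+_2(\RR)$-orbit \cite[Sec.\ 4]{FGLZ}. So $\Psi$ induces an involution $\varphi$ of $M$, and $(M,\varphi)$ is birational to $(Y,\iota)$.

Since $\CH_0(X)=\QQ$ and $H^3(X,\QQ)=0$, algebraically trivial cycles on $X$ vanish in all codimensions except three \cite{BS}. Hence $u=\ch(E_y)-\ch(E_{y'})$ is a homologically trivial one-cycle. The twist and the mutation fix such a class, so $\Psi(u)=-u$. Again by \cite{BS}, the diagonal of $X$ is the sum of $\{x\}\times X$ and of a cycle pushed forward from some $\Theta\in\CH^3(X\times W)$, where $j:W\to X$ resolves a divisor. Then $u=j_*\Theta_*u$ with $\Theta_*u\in\CH^2(W)$. So Lemma \ref{lem:crit} applies with $K$ as in \ref{sec:iso} and $L'=\Theta\circ\ch_3(\ku)$.

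\subsection{}\label{sec:omega}
The rest of the paper is devoted to case iii). Let $S$ be a projective K3 surface. For $m\geq2$ let $\Phi_m:\Db(S)\to\Db(S^{[m]})$ be the functor whose kernel is the universal ideal sheaf, and let $R_m$ be its right adjoint. Addington \cite[Thm.\ 3.1]{Add} proves that, as kernels,
\begin{equation}\label{eq:Add}
R_m\Phi_m\cong\id\oplus\id[-2]\oplus\ldots\oplus\id[-2m+2].
\end{equation}
Put $Z_0=S^{[2]}$, $\Phi=\Phi_2$, $R=R_2$ and $\Omega=\Omega_{Z_0}$. As usual, $2\delta$ is the class of the Hilbert--Chow divisor, and $q$ is the Beauville--Bogomolov form. On $Z_0$ one has $q(\delta)=-2$, $\int c_2\beta^2=30q(\beta)$, $h^1(\Omega)=21$, $\chi(\Omega)=-42$ and $\chi(\ko)=3$.

\begin{proposition}\label{prop:omega}
There is an isomorphism of kernels
$$R\circ(\Omega\otimes-)\circ\Phi\cong\id^{\oplus22}[-1].$$
\end{proposition}

\begin{proof}
For $a\in S$, the object $\Phi(\ko_a)$ is the ideal sheaf $J_a$ of the surface $S_a\subset Z_0$ of subschemes containing $a$. This surface is the blow-up of $S$ in $a$; call the exceptional curve $E$. For $a\ne a'$ the surfaces $S_a$ and $S_{a'}$ meet transversally in one point $p$. So the normal bundle $N$ of $S_a$ has $c_1(N)=E$ and $c_2(N)=1$, which gives $\int_{S_a}c_2(Z_0)=25+1+1=27$.

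We have $\ch(\Omega)=4-c_2+\ch_4(\Omega)$ with $\int\ch_4(\Omega)=-42-12=-54$. The class of $\Phi(\ko_S)$ is $[\ko]-[\ko(-\delta)]$. By Riemann--Roch and (\ref{eq:Add}),
\begin{align}
\chi(J_a,J_{a'}\otimes\Omega)&=4\cdot0+2\cdot27-54=0,\label{eq:chi1}\\
\chi(\Phi(\ko_S),J_a\otimes\Omega)&=4\cdot2+\tfrac12\textstyle\int c_2\delta^2=-22.\label{eq:chi2}
\end{align}
For all $a,a'$ we have $\Hom(J_a,J_{a'}\otimes\Omega)\subset H^0(\Omega)=0$. Since $\Omega$ is self-dual, Serre duality shows that $\Ext^4(J_a,J_{a'}\otimes\Omega)$ vanishes too.

Next we claim that $\Ext^1(J_a,J_{a'}\otimes\Omega)=0$ for $a\neq a'$. By the local-to-global spectral sequence it suffices to prove
$$H^0(S_a,\det N\otimes\Omega|_{S_a}\otimes\mathfrak m_p)=0\qquad\text{and}\qquad H^1(J_{a'}\otimes\Omega)=0.$$
On $S_a\setminus E=S\setminus\{a\}$ the bundle $\det N$ is trivial and $\Omega$ is $\Omega_S\oplus(T_a^*S\otimes\ko)$. Its sections there are the constant ones $\xi\in T_a^*S$. A non-zero one does not vanish at $p$, which proves the first equality.

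A non-zero $\xi$ does not extend to a section of $\Omega|_{S_a}$ either. Indeed, at the point of $E$ with direction $u\in T_aS$, the differential of the double cover ${\rm Bl}_\Delta(S\times S)\to Z_0$ kills a vector lying over $(u,-u)$. So an extension forces $\xi(u)=0$ for all $u$. Thus $H^0(\Omega|_{S_{a'}})=0$. Moreover $H^1(\Omega)\to H^1(\Omega|_{S_{a'}})$ is injective, because $H^2(Z_0)\to H^2(S_{a'})$ is. This proves the second equality, and the claim.

By Serre duality and (\ref{eq:chi1}), all groups $\Ext^i(J_a,J_{a'}\otimes\Omega)$ vanish for $a\neq a'$. So $C_a=R(J_a\otimes\Omega)$ is supported at $a$, and $\Ext^i(\ko_a,C_a)=0$ unless $1\leq i\leq3$. Looking at the lowest and the highest cohomology sheaf, one finds $C_a=Q_a[-1]$ for a sheaf $Q_a$ of finite length. The length is $22$ by (\ref{eq:chi2}).

A basis of $H^1(\Omega)$ and the Atiyah class of the kernel in the direction of $Z_0$ give $22$ morphisms of kernels $\Phi\to\Omega\otimes\Phi[1]$. By adjunction they define
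$$\id^{\oplus22}\longrightarrow R\circ(\Omega\otimes-)\circ\Phi[1].$$
On $\ko_a$ this is given by $22$ elements of $\Hom(\ko_a,Q_a)=\Ext^1(J_a,J_a\otimes\Omega)$. These are linearly independent: $H^1(\Omega)$ is the subspace of locally trivial classes, and the Atiyah class is not locally trivial, since $J_a$ is not locally free. Hence $\ko_a^{\oplus22}\to Q_a$ is injective, and so bijective. As this holds for all $a$, the morphism of kernels is an isomorphism.
\end{proof}

\subsection{}
The generator of $\NS(Y)$ has divisibility $1$ or $2$ in $H^2(Y,\ZZ)$, and divisibility $2$ forces $4\mid n$. In either case the moduli space of polarized manifolds of this type is irreducible \cite{Apo}. Choose $S$ of Picard number one with an ample class $H$ of square $2n$, which is primitive in the first case and twice a primitive class in the second. Put
$$Y_0=S^{[n]},\qquad\eta=H-\delta\in H^2(Y_0,\ZZ),\qquad h=H-\delta\in H^2(Z_0,\ZZ).$$
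Then $\eta$ has square two and the required divisibility, and $q(h)=2n-2$.

The class $h$ is ample. Indeed, $H$ is very ample and $S$ contains no line, so $h$ defines a finite map to a Grassmannian. The only exception is $H=2H'$ with $H'^2=2$, and then the nef cone of $Z_0$ is spanned by $H'$ and $3H'-2\delta$, see \cite[Sec.\ 13]{BM}.

On the $\mu_2$-gerbe of square roots of $\ko(\delta)$ over $Z_0$, consider the complexes
$$F_x=\Phi(I_x(H))\otimes\ko(\delta/2),\qquad x\in Y_0,$$
where $I_x\subset\ko_S$ is the ideal of $x$. By (\ref{eq:Add}),
\begin{equation}\label{eq:Ext}
\Ext^i(F_x,F_{x'})\cong\Ext^i(I_x,I_{x'})\oplus\Ext^{i-2}(I_x,I_{x'}).
\end{equation}
Since $-1\equiv1$ modulo $2$, the duality $\DD(F)=F^\vee[-1]$ preserves the category of complexes of weight one.

\begin{lemma}\label{lem:F}
{\rm i)} In cohomology, $\ch(F_x)=-h+h^3/(12q(h))$.

{\rm ii)} The semiregularity map of $F_x$ is injective for all $x\in Y_0$.

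{\rm iii)} For general $x\in Y_0$ there is a point $x'\ne x$ in $Y_0$ with $F_x\cong\DD(F_{x'})$.
\end{lemma}

\begin{proof}
i) The universal subscheme is a double cover of $Z_0$, and its relative Todd class is $(1+e^{-\delta})/2$. Since $\chi(I_x(H))=2$ and $\ch(I_x(H))=1+H$ in cohomology, Riemann--Roch gives
$$\ch(F_x)=2e^{\delta/2}-(2+H)\cosh(\delta/2)=-h+\Bigl(\frac{\delta^3}{24}-\frac{H\delta^2}{8}\Bigr).$$
By the Fujiki relation, the last term pairs with $\beta\in H^2(Z_0)$ to $q(h,\beta)/4$, whereas $\int h^3\beta=3q(h)q(h,\beta)$.

ii) The space $\Ext^2(F_x,F_x)$ has dimension two by (\ref{eq:Ext}). We use the first two components of the semiregularity map \cite{BF}, with values in $H^2(\ko)$ and $H^3(\Omega)$. Let $\bar\sigma$ generate $H^2(\ko)$. As $F_x$ has rank zero, $\bar\sigma\cdot\id$ maps to $(0,\pm\bar\sigma\wedge h)\neq0$. Choose $\xi\in H^1(T_{Z_0})$ with $\xi\lrcorner\,h\ne0$. The contraction of $\xi$ with the Atiyah class of $F_x$ has trace $\pm\xi\lrcorner\,h\ne0$. So the map has rank two.

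iii) For general $x$, the space $V=H^0(I_x(H))$ is a pencil with reduced base scheme $x\sqcup x'$, and the higher cohomology of $I_x(H)$ vanishes. The map $x\mapsto x'$ is Beauville's birational involution \cite{Bea}. Let $T$ be the spherical twist in $\ko_S$. The complex $T(I_x(H))[-1]$ is $V\otimes\ko_S\to I_x(H)$, in degrees $0$ and $1$. It is a line bundle away from $x'$, and near a point of $x'$ it is given by two local coordinates. Its dual is therefore the ideal of $x'$ up to a line bundle. Comparing determinants gives
$$T(I_x(H))\cong I_{x'}(H)^\vee[1].$$

We also have $T(I_z^\vee)\cong I_z$ for every $z\in Z_0$. To see this, write $I_z^\vee$ as the cone of $\omega_z[-2]\to\ko_S$, and let $G$ be the kernel of $H^0(\omega_z)\otimes\ko_S\to\omega_z$. Then $T(I_z^\vee)$ is the complex $G\to\ko_S$ in degrees $0$ and $1$. Its differential is given by a generator $\lambda$ of the $\ko_z$-module $H^0(\omega_z)^*$. The line $\ker(\lambda)$ is not a submodule of $\omega_z$, so it generates $\omega_z$. Hence $G\to\ko_S$ is surjective with kernel $I_z$.

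For the universal ideal $\ki$ on $S\times Z_0$ it follows that $T(\ki^\vee)\cong\ki\otimes P$, with $P$ a line bundle on $Z_0$. By Serre duality on $S$,
\begin{align*}
\Phi(I_x(H))&\cong\RHom_S(\ki^\vee,I_x(H))\cong\RHom_S(\ki\otimes P,I_{x'}(H)^\vee[1])\\
&\cong P^{-1}\otimes\Phi(I_{x'}(H))^\vee[-1].
\end{align*}
So $F_x\cong\DD(F_{x'})\otimes P'$ for a line bundle $P'$. Comparing $\ch_2$ by means of i) gives $h\cdot c_1(P')=0$. Hence $P'$ is trivial.
\end{proof}

\subsection{}\label{sec:def}
Let $\kz\to B$ be a smooth projective family over a smooth variety which is locally universal for $(Z_0,h)$ at $0\in B$. After an \'etale base change, the $\mu_2$-gerbe extends to $\kz$. Let $\km\to B$ be the moduli space of simple perfect complexes of weight one on the fibres, without negative self-extensions. It is a locally separated algebraic space, locally of finite type; apply \cite{Lie} on a Brauer--Severi scheme for the gerbe. The duality $\DD$ is an involution of $\km$ over $B$.

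We use the semiregularity theorem in the form proved by Pridham \cite{Pri}, which includes twisted perfect complexes: if the semiregularity map of a complex on a fibre is injective and its Chern character remains of Hodge type, then its deformations over the base are unobstructed. So by Lemma \ref{lem:F}, $\km\to B$ is smooth at all the points $F_x$. By (\ref{eq:Ext}), the map $Y_0\to\km_0$ is injective and bijective on tangent spaces, hence an open immersion.

Near $Y_0$ there is a universal complex $\kf$, twisted by a $\mathbb G_m$-gerbe on $\km$. After a further \'etale base change, some $F_x$ extends to a complex $\widetilde F$ over $B$. The determinant of $\RHom(\widetilde F,\kf)$ is a line bundle of weight $\chi(F_x,F_x)=4-4n\neq0$. So the twist comes from a $\mu_m$-gerbe, and $\ch(\kf)$ is defined in the whole family.

\begin{proposition}\label{prop:family}
Over a small analytic neighbourhood $B'$ of $0$ there is an open subset $\ky\subset\km^{\rm an}$, smooth and proper over $B'$ and with central fibre $Y_0$, such that the following holds.

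{\rm i)} $\Hom(F_y,F_{y'})=0$ for any two distinct points $y,y'$ of a fibre $Y_b$.

{\rm ii)} The family $\ky\to B'$ is a locally universal deformation of $(Y_0,\eta)$. Each $Y_b$ is projective and is Zariski open in $\km_b$.

{\rm iii)} For very general $b$ one has $\NS(Y_b)=\ZZ\eta$, and on a dense open subset of $Y_b$ the duality $\DD$ agrees with an anti-symplectic involution $\iota_b$ of $Y_b$.
\end{proposition}

\begin{proof}
The locus in $\km\times_B\km$ where $\Hom(F_y,F_{y'})\neq0$ is closed, and by (\ref{eq:Ext}) it meets $Y_0\times Y_0$ in the diagonal. Near a point of this diagonal, a minimal free model of $\RHom(F_y,F_{y'})$ begins with $\ko\to\ko^{\oplus2n}$. The $2n$ components of this map vanish on the relative diagonal. Their differentials are independent, as they are given by the Kodaira--Spencer isomorphism. So the locus equals the relative diagonal in a neighbourhood of $Y_0\times Y_0$. By compactness, this neighbourhood contains $U\times_BU$ for some open $U\supset Y_0$. Then $U$ is Hausdorff, and it is smooth over $B$ along the compact open subset $Y_0$ of its central fibre. Shrinking $U$, we obtain $\ky$ satisfying i).

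On $Y_0\times Z_0$, the complex $\kf$ is $R\Gamma(S,I_x\otimes I_z(H))$, twisted by $\ko(\delta/2)$ on $Z_0$ and by a fractional line bundle on $Y_0$, say of class $\beta$. It has rank zero and first Chern class $-\eta-h$. Because the rank is zero, $\det\kf$ is an untwisted line bundle. So $\eta$ remains algebraic on all $Y_b$. As $q(\eta)>0$, the hyperk\"ahler manifolds $Y_b$ are projective by Huybrechts' criterion \cite{HuyBasic}. By GAGA, $\kf$ is algebraic on $Y_b\times Z_b$, so $Y_b\to\km_b$ is an algebraic open immersion.

Let $e_i$ and $e_i^\vee$ be dual bases of $H^2(S)$. The K\"unneth component of $\ch_2(\kf)$ in $H^2(Y_0)\otimes H^2(Z_0)$ is
$$\sum e_i\otimes e_i^\vee-\eta\otimes\delta/2-\beta\otimes h,$$
where the first term comes from the locus $\{x\cap z\neq\emptyset\}$. By means of $q$ it defines the map
$$h^\perp\longrightarrow H^2(Y_0,\QQ),\qquad\gamma+t\delta\longmapsto\gamma+t\eta,$$
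where $\gamma\in H^2(S,\QQ)$ and $\gamma\cdot H=-2t$. This is an isometry onto $\eta^\perp$. It is flat in the family, and it is a morphism of Hodge structures on every fibre. So it identifies the period map of $\kz$ with that of $\ky$, which proves ii).

By Lemma \ref{lem:F}, iii), the open set $\{y\in\ky:\DD(y)\in\ky,\ \DD(y)\neq y\}$ meets $Y_0$. After shrinking $B'$ it meets every $Y_b$. Hence $\DD$ induces a non-trivial birational involution $\iota_b$ of $Y_b$. For very general $b$ the Picard number is one, so $\iota_b$ is biregular, and the only Hodge isometries of $\eta^\perp$ are $\pm1$. As automorphisms act faithfully on $H^2(Y_b,\ZZ)$, we get $\iota_b^*=-1$ on $\eta^\perp$.
\end{proof}

\subsection{}
On $\ky\times_{B'}\ky$ consider the twisted perfect complexes $\kr$ and $\kr'$ with fibres
$$\kr_{(y,y')}=\RHom(F_y,F_{y'}),\qquad\kr'_{(y,y')}=\RHom(F_y,F_{y'}\otimes\Omega_{Z_b}).$$

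\begin{proposition}\label{prop:rigid}
For all $b$ close to $0$, there is an isomorphism on $Y_b\times Y_b$
\begin{equation}\label{eq:rigid}
\kr^{\oplus22}\cong\kr'[1]\oplus\kr'[-1].
\end{equation}
\end{proposition}

\begin{proof}
Let $\ke$ be the complex on $Y_0\times Y_0$ with fibres $\RHom_S(I_x,I_{x'})$. Up to one and the same fractional line bundle, (\ref{eq:Add}) and Proposition \ref{prop:omega} give
$$\kr_0\cong\ke\oplus\ke[-2]\qquad\text{and}\qquad\kr'_0\cong\ke^{\oplus22}[-1].$$
This proves (\ref{eq:rigid}) for $b=0$.

Up to a shift, $\ke$ is the kernel of $\Phi_nR_n$. By adjunction and (\ref{eq:Add}), $\Ext^*(\ke,\ke)$ is a direct sum of even shifts of $HH^*(S)$, and so it vanishes in odd degrees. Hence there is no $\Ext^1$ between the two sides of (\ref{eq:rigid}) on the central fibre. The local $\RHom$ between the two sides is an untwisted perfect complex on $\ky\times_{B'}\ky$. By Grauert's theorem and base change, the isomorphism extends to a morphism over a neighbourhood of $0$. Its cone vanishes on the central fibre, and by properness on all nearby fibres. By GAGA, the resulting isomorphisms are algebraic.
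\end{proof}

We can now finish the proof. Take a very general $b$ close to $0$ and write $Z=Z_b$. We check the conditions of Lemma \ref{lem:crit} for $(Y_b,\iota_b)$ with
$$K=-\tfrac12\ch(\kr),\qquad W=Z,\qquad L'=\ch_2(\kf).$$

a) Restrict to $\{y\}\times(Y_b\setminus\{y\})$. By Proposition \ref{prop:family}, i) and Serre duality, the fibres of $\kr$ have cohomology only in degrees $1,2,3$ there. By (\ref{eq:rigid}), the fibres of $\kr'$ then have cohomology only in degree $2$. So the cohomology sheaves of $\kr$ are two twisted vector bundles $\mathcal H^1$ and $\mathcal H^3$, with $(\mathcal H^1)^{\oplus22}\cong(\mathcal H^3)^{\oplus22}$. Their rank is $2n-2$, as $\chi(F_y,F_{y'})=4-4n$. Thus $K_y=\ch(\mathcal H^1)$ away from $y$, and $c_{2n}(K_y)$ vanishes there. By the localization sequence, $c_{2n}(K_y)$ is a multiple of $[y]$.

The degree of this class is constant in the family. On the central fibre, $K$ is $-\ch(\ke)$ up to the twist by a fractional line bundle. Markman's formula \cite{MaGen} holds for every choice of universal sheaf, hence by polynomiality also for fractional twists. So the degree is one.

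b) For $\xi\in\CH^*(Z)$ put
$$\rho(\xi)=p_{Y_b*}\bigl(\xi^\vee\cdot\ch(\kf)\cdot{\rm td}(Z)\bigr)\in\CH^*(Y_b),$$
where $\xi^\vee=\sum(-1)^i\xi_i$. Since $\Omega_Z$ is self-dual, Riemann--Roch gives
$$\ch(\kr)_y=\rho(\ch F_y)\qquad\text{and}\qquad\ch(\kr')_y=\rho(\ch F_y\cdot\ch\,\Omega_Z).$$
By (\ref{eq:rigid}) we have $\ch(\kr')=-11\,\ch(\kr)$. Now let $\xi=\ch(F_y)-\ch(F_{y'})$. This class has no components of codimension $0$ or $1$, and $Z$ has dimension four. Hence $\xi\cdot\ch(\Omega_Z)=4\xi-c_2(Z)\cdot\xi_2$. It follows that $4\rho(\xi)-\rho(c_2(Z)\cdot\xi_2)=-11\rho(\xi)$, that is,
$$K_y-K_{y'}=-\tfrac1{30}\,\rho\bigl(c_2(Z)\cdot(L'_y-L'_{y'})\bigr).$$

c) For general $y$ we have $F_{\iota_b(y)}\cong F_y^\vee[-1]$, and so $L'_{\iota_b(y)}=-L'_y$.

Therefore $(Y_b,\iota_b)$ has property $(*)$. By Proposition \ref{prop:family}, ii), these $Y_b$ are the very general points of an analytic open subset of the irreducible moduli space of polarized manifolds that contains $Y$. The family of pairs chosen in \ref{sec:lattice} dominates this moduli space, and $\iota_b$ is the only non-trivial automorphism of $Y_b$. So Lemma \ref{lem:spec} gives $(*)$ for all members of that family. This settles case iii) and proves Theorem \ref{thm:main}.\qed

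\end{document}
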